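\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Lma}{Lemma}[section]
\newtheorem{Prop}[Lma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}
\title{Regularity for conformally invariant variational problems in every dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We prove that the critical points of smooth elliptic conformally invariant Lagrangians of first order are H\"older continuous, in every dimension $n\ge2$ and for every closed target manifold. This is the $n$-dimensional form of Hildebrandt's conjecture. The principal part of the system may couple the components in an arbitrary nonlinear way. In dimensions 2 and 3 we show that invariance under dilations is already sufficient, while invariance under rotations is not sufficient in any dimension. The proof uses no gauge and no moving frame. It is based on the conservation, across scales, of a suitable norm of the flux.}

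\section{Introduction}

When a variational integral is unchanged by the dilations of $\R^n$, its Euler--Lagrange system is critical. The nonlinearity is merely integrable, and this just fails to imply continuity. For instance $\vartheta=\log\log(1/|x|)$ belongs to $W^{1,n}$ near the origin and solves there
\begin{equation}\label{loglog}
-\dv(|D\vartheta|^{n-2}D\vartheta)=(n-1)|D\vartheta|^n .
\end{equation}
From this function J.~Frehse \cite{Fr1} built a bounded discontinuous solution of a planar system with quadratic growth. Minimizers are continuous by a comparison argument. For other critical points one has to find which feature of the Lagrangian excludes such behavior.

In dimension 2, F.~H\'elein proved that weakly harmonic maps are regular \cite{Hel}. T.~Rivi\`ere \cite{Riv} then proved S.~Hildebrandt's conjecture that the critical points of all elliptic conformally invariant Lagrangians are continuous. His proof rests on two facts. First, by a theorem of M.~Gr\"uter \cite{Gr}, a planar Lagrangian of this kind which is $C^2$ in the gradient is a Dirichlet energy plus the pull-back of a 2-form. Its principal part is therefore diagonal. Second, the system can be written $-\Delta u=\Omega\cdot\nabla u$ with $\Omega$ antisymmetric, and a change of gauge puts every such system in divergence form.

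Both facts are lost in higher dimension. There are many conformally invariant Lagrangians, such as
\begin{equation}\label{examples}
\int\big(|Du|_{h_1}^4+|Du|_{h_2}^4\big)^{n/4}\qquad\mbox{or, for $n=4$,}\qquad\int|Du|^4+c\,|u^*\varpi|^2 ,
\end{equation}
where $h_1,h_2$ are two metrics on the target, $\varpi$ is a 2-form and $c$ is small. In general their principal parts are not diagonal in any frame. Moreover, even for the $n$-Laplacian, an antisymmetric potential in $L^n$ does not force continuity, as was shown recently in \cite{Sch} and \cite{MaS2}. For the simplest Lagrangian $|Du|^n$, continuity was obtained for spheres and homogeneous targets (see \cite{Str}, \cite{ToW}), or under additional integrability assumptions (\cite{MPS}, \cite{MaS1}). The case of a general target is stated as an open problem in \cite{ScS} and \cite{Sch}. Our purpose is to treat the whole class at once, with no assumption on the algebraic form of the principal part.

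Let $B^n$ be the unit ball of $\R^n$, $n\ge2$. We call {\it elliptic scale invariant integrand} a continuous function $F(x,y,p)$ on $\overline{B^n}\times\R^m\times\R^{m\times n}$ which is smooth where $p\ne0$ and satisfies
\begin{equation}\label{hyp}
F(x,y,tp)=t^nF(x,y,p)\quad\mbox{for }t>0,\qquad F_{pp}(x,y,p)>0\quad\mbox{for }p\ne0 .
\end{equation}
Given a smooth $n$-form $\omega$ on $\R^m$, we consider
\begin{equation}\label{energy}
E(u)=\int_{B^n}F(x,u,Du)\,dx+\int_{B^n}u^*\omega .
\end{equation}
Its Euler--Lagrange system is
\begin{equation}\label{EL}
\dv F_p(x,u,Du)=G(x,u,Du),\qquad G\cdot e:=F_y\cdot e+d\omega_y(e,p_1,\dots,p_n),
\end{equation}
where $p_1,\dots,p_n$ are the columns of $p$.

Freeze $Y=(x,y)$ and fix $\xi\in\R^m$. As we recall in section~\ref{s-fund}, the system $\dv F_p(Y,D\Gamma)=0$ has a solution on $\R^n\setminus\{0\}$ of the form
\begin{equation}\label{fund}
\Gamma_{Y,\xi}(r\theta)=\xi\log r+w(\theta),\qquad\theta\in S^{n-1},
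\end{equation}
which is unique up to a constant. We call it a {\it fundamental solution}. Our main result reduces the regularity of all critical points to that of these particular maps.

\begin{Th}\label{th1}
Let $n\ge2$. Let $F$ be an elliptic scale invariant integrand whose fundamental solutions are $C^1$ away from the origin. Then every weak solution $u\in W^{1,n}\cap L^\infty(B^n,\R^m)$ of \eqref{EL} is locally H\"older continuous.
\end{Th}

The assumption holds automatically in the following situations. Let $N$ be a smooth closed submanifold of $\R^m$ and $\pi$ the nearest point projection onto $N$. Elliptic scale invariant integrands on $N$ are defined as above, with $y\in N$ and $p\in(T_yN)^n$. A map $u\in W^{1,n}(B^n,N)$ is a {\it crit\-i\-cal point} if $\frac{d}{dt}E(\pi(u+t\varphi))=0$ at $t=0$ for all $\varphi\in C_c^\infty(B^n,\R^m)$. No stationarity is required.

\begin{Th}\label{th2}
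Let $F$ be an elliptic scale invariant integrand on $N$ and let $\omega$ be a smooth $n$-form on $N$. Assume one of the following conditions.
\begin{itemize}
\item[i)] $n\ge2$ is arbitrary and $F$ is conformally invariant. That is, for some smooth metric $\mathfrak g$ on $\overline{B^n}$, we have $F(x,y,pR)=F(x,y,p)$ for every rotation $R$ of $(\R^n,\mathfrak g(x))$.
\item[ii)] $n=2$ or $n=3$.
\end{itemize}
Then every critical point of \eqref{energy} in $W^{1,n}(B^n,N)$ is locally H\"older continuous.
\end{Th}

Part i) is Hildebrandt's conjecture in dimension $n$. It applies to \eqref{examples} as well as to $|Du|^n$. Part ii) shows that in the plane, and in dimension 3, the rotations play no role: $F$ may be anisotropic both in the domain and in the target, and it need not be a power of a quadratic form. We assume smooth data, so we do not recover the results of \cite{Riv} on $C^2$ targets and on merely bounded mean curvature.

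Theorem~\ref{th1} follows from an estimate which says that, at small energy, the right-hand side $g:=G(x,u,Du)$ is negligible compared with the principal part. Denote by $\langle\cdot\rangle_S$ the mean over $S$, and let $V=1+|Du|$. For $q\in(n-1,n)$, $s=q/(q-n+1)>n$ and a ball $B$ of radius $r$, set
\[
\cA(B)=r\langle V^q\rangle_B^{1/q},\qquad
\cF(B)=\sup\Big\{\int g\cdot\psi\ :\ \psi\in W^{1,s}_0(B),\ \ r\langle|D\psi|^s\rangle_B^{1/s}\le1\Big\}.
\]
The equation gives $\cF(B)\le C\cA(B)^{n-1}$. The point is to make the constant small.

\begin{Th}\label{th3}
Under the assumptions of theorem~\ref{th1} there is $q\in(n-1,n)$ with the following property. For every $\delta>0$ there is $\ep>0$ such that every ball $B\subset B^n$ with $\int_BV^n\le\ep$ satisfies
\[
\cF(\tfrac14B)\le\delta\,\cA(B)^{n-1}.
\]
The numbers $q$ and $\ep$ depend on $u$ only through a bound on $\|u\|_\infty$.
\end{Th}

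The homogeneity in \eqref{hyp} cannot be replaced by growth conditions, even for an autonomous and rotation invariant Lagrangian. Frehse \cite{Fr2} gave a discontinuous planar extremal for an integrand which depends on $x$ in an irregular way. In the following variant there is no dependence on $x$.

\begin{Th}\label{th4}
Let $n\ge2$ and $N=S^1$. There is an integrand $F(y,|p|)$, smooth for $p\neq0$, with $F_{pp}\ge c|p|^{n-2}$ and $|\p_y^k\p_p^lF|\le C_{k,l}|p|^{n-l}$, which has a discontinuous $W^{1,n}$ critical point on some ball.
\end{Th}

\noindent{\bf Conservation laws and necks.}

Call $f(B)=\int_Bg$, which is the flux of $F_p$ through $\p B$, the {\it force} on $B$. In \eqref{loglog} the force on $B(0,r)$ fades slowly as $r\to0$, and this is how an integrable $g$ sustains a singularity. We show that for \eqref{EL} the force cannot fade. On a long annulus where $u$ resembles a fundamental solution (a {\it neck}), Noether's law for dilations keeps a certain Finsler norm of the force constant. Where a neck branches, the forces add up, so the sum of their norms cannot decrease as one moves inwards. The errors are superlinear and can be summed over all generations of branches. Since $g\in L^1$, the total force on the late generations tends to zero. Hence the force was negligible from the start.

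Several ingredients come from elsewhere. The use of the Pohozaev identity on necks goes back to J.~Sacks and K.~Uhlenbeck \cite{SaU}. Our nested balls are a variant of the Boutroux--Cartan lemma and of the ball constructions of \cite{Je} and \cite{Sa}. The principle that an endpoint estimate is decided by the fundamental solution underlies Maz'ya's $\Phi$-inequalities, whose proof by D.~Stolyarov \cite{Sto} also follows chains of heaviest cubes. The decay lemma combines Widman's hole filling with the Hodge decomposition of \cite{IwS}, as is usual for $n$-Laplace systems. The Hardy inequality \eqref{hardy} is the device used for $p$-harmonic maps with small range in \cite{FaR}.

\medskip
\noindent{\bf Question :} {\it For $n\ge4$, does theorem~\ref{th1} hold without the assumption on the fundamental solutions?}
\medskip

Section 2 contains the proofs of theorems~\ref{th1}, \ref{th2} and \ref{th3}, granting one inequality on necks. That inequality is established in section 3. The example of theorem~\ref{th4} is given in section 4. The appendix collects the elliptic estimates that we use.

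\section{Proof of theorems \ref{th1}, \ref{th2} and \ref{th3}.}

The point $Y=(x,y)$ ranges over $\overline{B^n}\times\{|y|\le\|u\|_\infty+1\}$. The constants $c,C$ depend only on $n,m,F,\omega$ and a bound on $\|u\|_\infty$. Balls are open. With $\Xi=|p|+|p'|$, assumption \eqref{hyp} gives $F\simeq|p|^n$ and
\begin{equation}\label{struct}
\begin{gathered}
(F_p(Y,p)-F_p(Y,p'))\cdot(p-p')\ge c\,\Xi^{n-2}|p-p'|^2,\\
|F_p(Y,p)-F_p(Y',p')|\le C\,\Xi^{n-2}(|p-p'|+\Xi|Y-Y'|),\\
|G(Y,p)-G(Y',p')|\le C\,\Xi^{n-1}(|p-p'|+\Xi|Y-Y'|).
\end{gathered}
\end{equation}
A {\it test function} on $U$ is a map in $W^{1,n}(U)\cap C^0(\overline U)$. We write
\[
\|\varphi\|_{*,U}=\sup_U|\varphi|+\|D\varphi\|_{L^n(U)},\qquad
I_U(v;\varphi)=\int_UF_p(x,v,Dv)\cdot D\varphi+G(x,v,Dv)\cdot\varphi .
\]

\subsection{Fundamental solutions and the norm of a force.}\label{s-fund}

Define
\begin{equation}\label{cell}
\Lambda(Y,\xi)=\min_{w\in W^{1,n}(S^{n-1},\R^m)}\int_{S^{n-1}}F(Y,\xi\otimes\theta+\nabla_\theta w)\,d\theta .
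\end{equation}
By strict convexity the minimizer $w$ of mean zero is unique. Its Euler--Lagrange equation says exactly that \eqref{fund} solves $\dv F_p(Y,D\Gamma)=0$ away from the origin.

Put $P=\xi\otimes\theta+\nabla_\theta w$, so that $|P|\ge|\xi|$. Under the assumption of theorem~\ref{th1}, $w$ is $C^1$. For $\xi\ne0$ its equation is then uniformly elliptic, so $w$ is smooth. The linearized operator is self-adjoint and its kernel consists of the constants. By the implicit function theorem and uniqueness, $w$ depends smoothly on $(Y,\xi)$ for $\xi\ne0$. Compactness and homogeneity give
\begin{equation}\label{smoothw}
\|w\|_{C^k(S^{n-1})}\le C_k|\xi|\qquad\mbox{for every }k .
\end{equation}

The function $\Lambda(Y,\cdot)$ is convex, $C^1$, positively $n$-homogeneous and comparable to $|\xi|^n$. Its gradient
\[
\Lambda_\xi(Y,\xi)=\int_{S^{n-1}}F_p(Y,P)\theta\,d\theta
\]
is the flux of $\Gamma_{Y,\xi}$, and it takes every value in $\R^m$. We introduce the dual pair of (possibly non symmetric) norms
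\[
|\xi|_Y=(n\Lambda(Y,\xi))^{1/n},\qquad|f|^*_Y=\sup\{f\cdot\xi:|\xi|_Y\le1\}.
\]
With $n'=n/(n-1)$, convexity and homogeneity give
\begin{equation}\label{dual}
|\Lambda_\xi(Y,\xi)|_Y^*=|\xi|_Y^{n-1},\qquad n'(\Lambda_\xi\cdot\xi-\Lambda)=|\xi|_Y^n .
\end{equation}
Since $|F_Y|\le CF$, we also have
\begin{equation}\label{base}
|\xi|_Y\le e^{C|Y-Y'|}|\xi|_{Y'},\qquad|f|^*_Y\le e^{C|Y-Y'|}|f|^*_{Y'} .
\end{equation}

\subsection{A mass and a tree of balls.}\label{s-tree}

Fix $q$ as in lemma~\ref{A2}. Given $\delta>0$, define the {\it mass} of an open set $U\subset B^n$ by
\[
\cM(U)=\sup\sum_i\big(\cF(\tfrac14B_i)-\delta\cA(B_i)^{n-1}\big)_+ ,
\]
where the supremum is over all families of disjoint balls $B_i\subset U$. The mass is monotone, and it is superadditive on disjoint sets. By its definition, and because $W^{1,s}\subset L^\infty$,
\begin{equation}\label{mass}
\cF(\tfrac14B)\le\delta\cA(B)^{n-1}+\cM(B),\qquad\cM(U)\le C\int_U|Du|^n .
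\end{equation}
Theorem~\ref{th3} asserts that balls of small energy have no mass.

\begin{Lma}\label{pot}
There are $\delta_0,d\in(0,1)$, with $21^d\le1.01$, such that the following holds for $\delta\le\delta_0$. Let $B(x,R)\subset B^n$, $\Theta>0$ and $0\le\rho\le R$. Assume that $\cA(B(x,R))^{n-1}\le\Theta R^d$ and that $\cM(B(x,t))\le\Theta t^d$ for $\rho\le t\le R$. Then $\cA(B(x,t))^{n-1}\le C\Theta t^d$ for all positive $t\in[\rho,R]$.
\end{Lma}

\noindent{\bf Proof of lemma~\ref{pot}.} Let $\alpha=d/(n-1)$, $t_k=2^{-k}R$ and $X_k=\cA(B(x,t_k))(\Theta t_k^d)^{-1/(n-1)}$. Then $X_0,X_1,X_2\le C$. As long as $t_k\ge\rho$, lemma~\ref{A2} and \eqref{mass} give
\[
X_{k+3}\le8^\alpha\big(\lambda X_{k+2}+C\delta^{1/(n-1)}X_k+C\big),
\]
with $\lambda<1$. Choose $\delta_0$ and $d$ so small that $8^\alpha(\lambda+C\delta_0^{1/(n-1)})<1$. Then the $X_k$ stay bounded. \hfill$\Box$

\medskip
From now on $\delta\le\delta_0$ and $\alpha=d/(n-1)$. Fix a ball $B^0\subset B^n$ of radius $R_0$ and a small number $\sigma\le1/100$. Constants will not depend on $\sigma$ unless they are written $C_\sigma$. Put
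\[
\mu=\cM(B^0)+\cA(B^0)^{n-1},\qquad\Theta_k=2^k\mu(\sigma R_0)^{-d},\qquad M(x,t)=\cM(B(x,t)\cap B^0).
\]
For $x\in\R^n$ let $\rho_k(x)=\sup\{t>0:M(x,t)>\Theta_kt^d\}$, with $\sup\emptyset=0$. Then $\rho_k\le\sigma R_0$. Since $M(x,\cdot)$ is monotone,
\begin{equation}\label{stop}
M(x,t)\le\Theta_kt^d\quad\mbox{for }t\ge\rho_k(x),\qquad\mbox{with equality for }t=\rho_k(x).
\end{equation}
If $\sigma$ is small, lemma~\ref{pot} applies with $R=R_0/4$ and yields
\begin{equation}\label{amp}
\cA(B(x,t))^{n-1}\le C\Theta_kt^d\qquad\mbox{for }x\in\tfrac34B^0,\quad\rho_k(x)\le t\le R_0/4 .
\end{equation}
We say that $x$ is {\it $k$-regular} if $\rho_k(x)=0$. It is then also $(k+1)$-regular. At such a point of $\frac34B^0$, \eqref{amp} and Poincar\'e's inequality show that the means $\langle u\rangle_{B(x,t)}$ converge, to a limit that we take as $u(x)$. The usual telescoping argument gives
\begin{equation}\label{holdreg}
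|u(x)-u(x')|\le C\Theta_k^{1/(n-1)}|x-x'|^\alpha\qquad\mbox{for $k$-regular }x,x'\in\tfrac34B^0 .
\end{equation}

Because $d$ is small, the other points can be enclosed in disjoint balls.

\begin{Lma}\label{tree}
There are countable families $\cT_0,\cT_1,\dots$ of balls with closures in $\frac34B^0$, called nodes, with the following properties. We denote by $r_B$ the radius of $B$ and put $a_B=\cM(B)^{1/(n-1)}$.
\begin{itemize}
\item[i)] The balls of $\cT_k$ have disjoint closures and radii at most $10\sigma R_0$. If $B'\in\cT_{k+1}$, then $2B'\subset B$ for some $B\in\cT_k$. We call $B'$ a child of $B$.
\item[ii)] The points of $\frac12B^0$ outside the balls of $\cT_0$ are $0$-regular. If $B\in\cT_k$, the points of $\p B$ are $k$-regular, and the points of $B$ outside its children are $(k+1)$-regular.
\item[iii)] If $B\in\cT_k$, then $\frac12\Theta_kr_B^d\le\cM(B)\le\Theta_kr_B^d$.
\item[iv)] For every node $B$ we have $\cA(B)+r_B\langle V^q\rangle_{\p B}^{1/q}\le Ca_B$. The trace of $u$ is in $W^{1,q}(\p B)$, with gradient bounded by $V$. For every test function $\varphi$ on $B$, $I_B(u;\varphi)=\int_{\p B}F_p(x,u,Du)\nu\cdot\varphi$, where $\nu$ is the outer normal.
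\end{itemize}
\end{Lma}

\noindent{\bf Proof of lemma~\ref{tree}.} We proceed by induction on $k$. Let $S=\R^n$ if $k=0$, and let $S$ be a ball of $\cT_{k-1}$ otherwise. By Vitali's lemma there are points $x_i\in S$ with $\rho_i:=\rho_k(x_i)>0$ such that the balls $B(x_i,\rho_i)$ are disjoint and the balls $B(x_i,5\rho_i)$ cover the points of $S$ which are not $k$-regular. By \eqref{stop} and superadditivity, $\sum\rho_i^d<\infty$.

Fix $i$. Consider the indices $j\ne i$ such that $\rho_j\le\rho_i$ and $\overline B(x_j,10\rho_j)$ meets $\overline B(x_i,10\rho_i)$. For these $j$ we have $B(x_j,\rho_j)\subset B(x_i,21\rho_i)$. Hence \eqref{stop} gives $\rho_i^d+\sum_j\rho_j^d\le(21\rho_i)^d$, and so
\[
\sum_j\rho_j/\rho_i\le\sum_j(\rho_j/\rho_i)^d\le1/100 .
\]
The radii $r\in(8\rho_i,10\rho_i)$ for which $\p B(x_i,r)$ meets one of these balls $\overline B(x_j,10\rho_j)$ thus form a set of measure at most $\rho_i/5$. We choose $r_i$ outside this set and put $B_i=B(x_i,r_i)$. When $x_i\in\frac34B^0$, Fubini's theorem and \eqref{amp} allow us to require iv) as well. (The formula for $I_B$ holds for almost every radius and a countable set of $\varphi$ dense in $C^1$, hence for all test functions.) Property iii) follows from \eqref{stop}.

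Any two of the $B_i$ are nested or have disjoint closures, and each lies in a maximal one. We keep the maximal ones. They cover the points of $S$ which are not $k$-regular, so their boundary points lying in $S$ are $k$-regular. If $k=0$, we retain only those which meet $\frac12B^0$. If $k\ge1$, no $(k-1)$-regular point $x'$ lies within $20\rho_i$ of $x_i$, since otherwise
\[
2\Theta_{k-1}\rho_i^d=M(x_i,\rho_i)\le M(x',21\rho_i)\le1.01\,\Theta_{k-1}\rho_i^d .
\]
As $\p S$ is $(k-1)$-regular, this gives $2B_i\subset S$. The lemma is proved. \hfill$\Box$

\medskip
For each node $B$ put $f(B)=\int_Bg$. Choose a point $x\in\p B$ and set
\[
Y_B=(x,u(x)),\qquad[B]=|f(B)|^*_{Y_B}.
\]
By iv), $[B]\le Ca_B^{n-1}$ and $r_B\le Ca_B$.

The descendants $D$ of $B$ with $\cM(D)>\frac12\cM(B)$, together with $B$, form a chain $B=D_0\supset D_1\supset\dots\supset D_J$, by superadditivity. The chain is finite by \eqref{mass}, since the radii tend to $0$ along any infinite chain. We call {\it holes} of $B$ the children of $D_0,\dots,D_J$ which do not belong to the chain. The holes $B_i$ are disjoint and
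\begin{equation}\label{holes}
\cM(B_i)\le\tfrac12\cM(B),\qquad\sum_i\cM(B_i)\le\cM(B).
\end{equation}
The following inequality is proved in section 3. It is essential that the constant in front of the sum is $1$.

\begin{Prop}\label{neck}
There are $\kappa,a_0>0$ such that every node $B$ with $a_B\le a_0$, with holes $B_i$, satisfies
\[
[B]\le\sum_i[B_i]+Ca_B^{n-1+\kappa}.
\]
\end{Prop}

\noindent{\bf Filling a family of nodes.} Let $B_i=B(x_i,r_i)$ be disjoint nodes and $a_i=a_{B_i}$. Let $v$ be equal to $u$ outside the $B_i$, and to the harmonic extension of $u|_{\p B_i}$ inside $B_i$. Since $q>n-1$, the space $W^{1,q}(\p B_i)$ embeds in $W^{1-1/n,n}(\p B_i)$. So iv) and the classical estimates for the Poisson integral give
\begin{equation}\label{fill}
\|Dv\|_{L^n(B_i)}\le Ca_i,\qquad[v]_{C^\alpha(\overline{B_i})}\le C[u]_{C^\alpha(\p B_i)} .
\end{equation}
As $\sum a_i^n<\infty$, $v$ is in $W^{1,n}$. Put $\tau_i(\varphi)=I_{B_i}(u;\varphi)-I_{B_i}(v;\varphi)$. If $U$ contains all the $B_i$, then
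\begin{equation}\label{eqv}
I_U(v;\varphi)=I_U(u;\varphi)-\sum_i\tau_i(\varphi).
\end{equation}
By iv) and \eqref{fill}, for every test function $\varphi$ and every $e\in\R^m$,
\begin{equation}\label{tau}
|\tau_i(\varphi)-f(B_i)\cdot e|\le Ca_i^{n-1}\big(\|\varphi-e\|_{*,B_i}+a_i|e|\big).
\end{equation}

\subsection{Proof of theorem~\ref{th3}.}

We may assume $\delta\le\delta_0$. Let $B^0$ be a ball for which $\mu$ is small, and let $B$ be a node. Apply proposition~\ref{neck} to $B$, then to its holes, then to their holes, and so on. By \eqref{holes}, the balls of the $l$-th generation have masses at most $2^{-l}\cM(B)$ and total mass at most $\cM(B)$. Their error terms therefore add up to at most $C2^{-l\kappa/(n-1)}a_B^{n-1+\kappa}$. By iii) their total volume tends to $0$ as $l\to\infty$. Since $g\in L^1$, the sum of the norms of their forces tends to $0$ too. Hence
\begin{equation}\label{force}
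|f(B)|\le Ca_B^{n-1+\kappa}\qquad\mbox{for every node }B .
\end{equation}

Let now $B_i$ be the balls of $\cT_0$, and let $v$ be obtained by filling them. We have $\sum a_i^{n-1}\le\mu$. By ii), \eqref{holdreg} and \eqref{fill}, $v$ is continuous on $\frac12B^0$, with oscillation at most $C_\sigma\mu^{1/(n-1)}$. Let $y$ be one of its values there, and let $\chi\in C_c^\infty(\frac12B^0)$ be a cut-off function equal to $1$ on $\frac14B^0$. Insert $\varphi=\chi^n(v-y)$ in \eqref{eqv} and use \eqref{tau} with $e=0$. If $\mu$ is small, depending on $\sigma$, the term containing $G$ is absorbed and we get
\begin{equation}\label{root}
\int_{\frac14B^0\setminus\bigcup B_i}|g|\le C\int_{\frac14B^0}|Dv|^n\le C_\sigma\mu^{n'} .
\end{equation}
Let $\psi$ be admissible in the definition of $\cF(\frac14B^0)$. By Morrey's inequality, $|\psi|\le C$ and $\osc_{B_i}\psi\le C\sigma^{1-n/s}$. By iv),
\[
\int_{B_i}g\cdot\psi=f(B_i)\cdot\psi(x_i)+\int_{\p B_i}F_p\nu\cdot(\psi-\psi(x_i))-\int_{B_i}F_p\cdot D\psi .
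\]
The last two terms are at most $C\sigma^{1-n/s}a_i^{n-1}$, by iv) and H\"older's inequality with exponents $q/(n-1)$ and $s$. Together with \eqref{force} and \eqref{root}, this gives
\[
\cF(\tfrac14B^0)\le\big(C\sigma^{1-n/s}+C\mu^{\kappa/(n-1)}+C_\sigma\mu^{1/(n-1)}\big)\mu\le\delta\mu ,
\]
if we choose first $\sigma$ and then $\mu$ small enough. In other words,
\[
\cF(\tfrac14B^0)-\delta\cA(B^0)^{n-1}\le\delta\cM(B^0).
\]
Let $U$ be a ball with $\int_UV^n\le\ep$. If $\ep$ is small, the last inequality holds for every ball $B^0\subset U$. Summing it over disjoint balls, we obtain $\cM(U)\le\delta\cM(U)$. Since $\cM(U)$ is finite, it vanishes, and theorem~\ref{th3} follows from \eqref{mass}. \hfill$\Box$

\subsection{Proof of theorem~\ref{th1}.}

Take $\delta=\delta_0$. We have just seen that $\cM$ vanishes on all sufficiently small balls. Lemma~\ref{pot} with $\rho=0$ then bounds $t^{-\alpha}\cA(B(x,t))$ for small $t$, locally uniformly in $x$. By Morrey's Dirichlet growth theorem, $u\in C^{0,\alpha}_{loc}$. \hfill$\Box$

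\subsection{Proof of theorem~\ref{th2}.}

We first extend $F$ to $\R^m$. In case i), norms of matrices are taken with respect to $\mathfrak g(x)$. Let $Z$ be a random $m\times n$ matrix with a smooth compactly supported density that depends only on $|Z|$. For $y$ near $N$, $P\in(T_{\pi(y)}N)^n$ and $t\in\R$, put
\[
\hat F(x,y,P,t)=\mathbb E\,F(x,\pi(y),P+t\,d\pi_yZ).
\]
This function is even in $t$ and $n$-homogeneous in $(P,t)$. It is smooth for $(P,t)\ne0$. Indeed, for $t\neq0$ it is a convolution in a local trivialization of $TN$, and for $|t|\ll|P|$ the argument of $F$ stays away from $0$. Its Hessian in $(P,t)$ is positive definite, because $d\pi_yZ$ is not constant. An even smooth function of $t$ is a smooth function of $t^2$, and $\hat F_t/t>0$. Hence $\hat F(x,y,P,|Q|)$ is smooth, with positive definite Hessian, for $(P,Q)\ne0$.

Let $\chi$ be a cut-off function supported in a tubular neighborhood of $N$ and equal to $1$ near $N$. Then
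\[
\tilde F(x,y,p)=\chi(y)\,\hat F(x,y,d\pi_yp,|p-d\pi_yp|)+(1-\chi(y))|p|^n
\]
is an elliptic scale invariant integrand on $\R^m$. It is conformally invariant in case i). Let $\tilde E$ be the energy defined by $\tilde F$ and $\chi\pi^*\omega$. For $u_t=u+t\varphi$ we have $|Du_t-d\pi_{u_t}Du_t|\le C_\varphi|t|V$. Since $\hat F$ is even in its last variable,
\[
\tilde E(u_t)=E(\pi(u_t))+O(t^2).
\]
So $u$ is a bounded weak solution of the Euler--Lagrange system of $\tilde E$. It remains to check that the fundamental solutions of $\tilde F$ are $C^1$ away from the origin.

In case i), note that fundamental solutions are characterized by the frozen system and by $x\cdot D\Gamma=\xi$. Both conditions are invariant under linear changes of variables, so we may assume that $\mathfrak g$ is Euclidean at the frozen point. By uniqueness the minimizer in \eqref{cell} is invariant under rotations. Thus $w=0$ and $\Gamma=\xi\log r$.

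In case ii) with $n=2$, the equation for $w$ says that $F_p(Y,\xi\otimes\theta+w'\otimes\theta^\perp)\theta^\perp$ is constant. So $w'$ is smooth by the implicit function theorem. For $n=3$ and $\xi\ne0$, the equation for $w$ reads $\dv b(\theta,Dw)=0$ in a chart of $S^2$. Here $b$ is smooth, $b_p$ is positive definite with eigenvalues comparable to $1+|p|$, and $|b|+|b_\theta|\le C(1+|p|)^2$. Weak solutions of such non degenerate systems in two variables, with growth exponent at least $2$, have H\"older continuous gradients (see \cite{Be}). Theorem~\ref{th1} now applies. \hfill$\Box$

\section{Conservation laws along necks.}

This section is devoted to the proof of proposition~\ref{neck}. Let $B\in\cT_k$ be a node, with chain $D_0\supset\dots\supset D_J$ and holes $B_i=B(x_i,r_i)$. We write $a=a_B$, which is assumed small, and $a_i=a_{B_i}$. Thus $\sum a_i^{n-1}\le a^{n-1}$. Let $v$ be obtained by filling the holes.

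\subsection{First estimates.}

Let $z$ be the center of $D_J$ and put $\varrho(x)=|x-z|+r_{D_J}$. By lemma~\ref{tree} iii), $\Theta_{k+l}\,r_{D_l}^d\simeq a^{n-1}$, so consecutive radii in the chain are comparable. By i), the distance from $z$ to $\p D_l$ is comparable to $r_{D_l}$. Hence $\varrho\simeq r_{D_l}$ on $\overline{D_l}\setminus D_{l+1}$, where $D_{J+1}=\emptyset$. In particular $\varrho$ varies by a bounded factor on each hole, and iii) gives
\begin{equation}\label{radius}
r_i/\varrho(x_i)\le C(a_i/a)^{n-1}.
\end{equation}
From ii), \eqref{holdreg} and \eqref{fill} we obtain
\begin{equation}\label{holdv}
|v(x)-v(x')|\le Ca\Big(\frac{|x-x'|}{\min(\varrho(x),\varrho(x'))}\Big)^\alpha\qquad\mbox{for all }x,x'\in\overline B .
\end{equation}
(If $x$ lies in a hole and $x'$ does not lie in that hole, pass through the point where the segment $[x,x']$ leaves it.)

Let $\chi$ be a cut-off function equal to $1$ on $\{r\le\varrho\le2r\}$ and supported in $\{r/2\le\varrho\le4r\}$. It need not vanish on $\p B$. Let $y$ be a value of $v$ on its support. For $\varphi=\chi^n(v-y)$ and $U=B$, the right-hand side of \eqref{eqv} is $O(a^n)$, by iv) and \eqref{tau}. Since $|v-y|\le Ca$ on the support, the term containing $G$ is absorbed, and
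\begin{equation}\label{shell}
\int_{B\cap\{r\le\varrho\le2r\}}|Dv|^n\le Ca^n\qquad\mbox{for every }r>0 .
\end{equation}

We pass to cylindrical coordinates $x=z+e^t\theta$. A dot denotes $\p_t$, and $\nabla v=\dot v\otimes\theta+\nabla_\theta v=e^tDv$. By homogeneity, $I$ and $\|\cdot\|_*$ keep the same form, with $\nabla$ in place of $D$ and $dt\,d\theta$ in place of $dx$. Choose integers $j_-\le j_+$ such that $e^{j_-}\simeq r_{D_J}$, $e^{j_+}\simeq r_B$ and $B(z,e^{j_++1})\subset B$. Put
\[
W(j,\ell)=\{|t-j|<\ell\},\qquad b(j,\ell)=\sum_{B_i\cap W(j,\ell)\ne\emptyset}a_i^{n-1}.
\]
An integer $j\in[j_-,j_+]$ is called {\it $\ell$-good} if
\[
[j-2\ell,j+2\ell]\subset[j_-,j_+]\qquad\mbox{and}\qquad b(j,2\ell)\le a^{n-1}\ell^{-2}.
\]
Each hole meets a bounded number of the {\it shells} $\{j\le t\le j+1\}$, $j\ge j_-$. Therefore at most $C\ell^3$ integers of $[j_-,j_+]$ fail to be $\ell$-good.

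We shall use two values of $\ell$. Let $\beta=\alpha/(2n^2)$ and $\gamma=\beta/8$, and fix an integer $K\ge4/\gamma$. Let $\ell_1$ be the integer part of $a^{-1/(7K)}$, and put
\[
\ell_2=\ell_1^K,\qquad A_0=a\,\ell_1^{-\beta/2}.
\]
Thus $\ell_1$ is large and $a\le\ell_2^{-7}$. Below, $\ell$ denotes either $\ell_1$ or $\ell_2$.

Let $\eta$ be a smooth nonincreasing function, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\frac12,\infty)$, and let $\eta_j=\eta(t-j)$. Let $y_j$ be a value of $v$ on $\{t=j\}$. Define
\[
Y_j=(z,y_j),\qquad f_j=-\int\dot\eta_j\,F_p(x,v,\nabla v)\theta,\qquad\Sigma_j=\sum_i\eta_j(x_i)[B_i].
\]
Choose $\xi_j$ with $\Lambda_\xi(Y_j,\xi_j)=f_j$. By \eqref{dual} and \eqref{shell},
\begin{equation}\label{fj}
|f_j|^*_{Y_j}=|\xi_j|_{Y_j}^{n-1}\le Ca^{n-1}.
\end{equation}
Let $\Gamma_j$ be the fundamental solution $\Gamma_{Y_j,\xi_j}$ with pole at $z$. For good $j$ we normalize it so that $v-\Gamma_j$ has mean zero on $W(j,4)$.

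\subsection{Comparison with a fundamental solution.}

\begin{Lma}\label{close}
If $j$ is $\ell$-good, then $\|v-\Gamma_j\|_{*,W(j,4)}\le Ca\,\ell^{-\beta}$.
\end{Lma}

\noindent{\bf Proof of lemma~\ref{close}.} This is an estimate of Saint-Venant type. Put $w=v-\Gamma_j$ and $S=F_p(Y_j,\nabla v)-F_p(Y_j,\nabla\Gamma_j)$. On $W(j,2\ell)$ we have $|w|+|(x,v)-Y_j|\le Ca\ell$, by \eqref{holdv} and $r_B\le Ca$. On each shell, $\|\nabla w\|_{L^n}\le Ca$ and $\|S\|_{L^{n'}}\le Ca^{n-1}$.

Let $\varphi$ be a test function which vanishes outside $W(j,2\ell)$ and satisfies $\|\varphi\|_*\le Ca\ell$ on each shell. We use \eqref{eqv}, \eqref{tau} and the equation of $\Gamma_j$. Freezing the coefficients and dropping $G$ costs at most $Ca^n\ell\cdot a\ell$ on each of the $4\ell$ shells. Hence
\begin{equation}\label{Sphi}
\Big|\int S\cdot\nabla\varphi\Big|\le C(a^n\ell^2+a^{n-1}\ell^{-2})\,a\ell\le Ca^n/\ell .
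\end{equation}

Let $\bar w(t)$ be the mean of $w$ on the sphere $\{t\}\times S^{n-1}$. Let $\chi(t)$ be a cut-off function supported in $W(j,2\ell)$, with $|\dot\chi|\le C/\ell$. Put $e=\int\dot\chi\bar w\,dt$, so that $|e|\le Ca\ell$. Since $\int\dot\eta_j\,dt=-1$, the map
\[
\varphi=\chi w-\int_{-\infty}^t(\dot\chi\bar w+\dot\eta_je)
\]
is admissible in \eqref{Sphi}. Its gradient is
\[
\nabla\varphi=\chi\nabla w+\dot\chi\,(w-\bar w)\otimes\theta-\dot\eta_j\,e\otimes\theta .
\]
By the choice of $\xi_j$ we have $|\int\dot\eta_jS\theta|\le Ca^n$, so the last term contributes at most $Ca^{n+1}\ell$. Using \eqref{struct} and Poincar\'e's inequality on the spheres, we get
\[
\int\chi|\nabla w|^n\le\frac{Ca^n}{\ell}+\frac{Ca^{n-1}}{\ell}\sum\|\nabla w\|_{L^n(\mathrm{shell})},
\]
where the sum is over the shells which meet the support of $\chi$.

First take $\chi=1$ on $W(j,\ell)$. This gives $\int_{W(j,\ell)}|\nabla w|^n\le Ca^n$. Next take $\chi$ supported in $W(j,\ell)$ and equal to $1$ on $W(j,4)$. By H\"older's inequality the sum is now at most $Ca\ell^{1-1/n}$, so $\|\nabla w\|_{L^n(W(j,4))}\le Ca\ell^{-1/n^2}$. The same bound holds for $\|w\|_{L^n(W(j,4))}$, and $[w]_{C^\alpha(W(j,4))}\le Ca$ by \eqref{holdv}. Interpolation gives the bound on $\sup|w|$. \hfill$\Box$

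\subsection{Comparison with a smooth solution.}

The error in lemma~\ref{close} cannot be summed over the shells, whose number is not controlled. We need an approximation whose error is proportional to the mass of the nearby holes. For $A>0$ we write
\[
Q_A(w)=A^{n-2}(|w|^2+|\nabla w|^2)+|\nabla w|^n .
\]

\begin{Lma}\label{repl}
Let $j$ be $\ell$-good and assume that $A:=|\xi_j|_{Y_j}\ge A_0/2$. Then there is a smooth solution $h_j$ of \eqref{EL} on $W(j,2)$, whose choice does not depend on $\ell$, such that
\begin{gather}
\|h_j-\Gamma_j\|_{C^5(W(j,2))}+\|v-h_j\|_{*,W(j,2)}\le C\ell^{-\gamma}A,\label{r1}\\
\int_{W(j,2)}Q_A(v-h_j)\le C\ell^{-\gamma}A\,b(j,3).\label{r2}
\end{gather}
\end{Lma}

\noindent{\bf Proof of lemma~\ref{repl}.} Put $W=W(j,3)$, $b=b(j,3)$ and $\ep=\ell^{-\beta/2}$. Since $a\le2A\ell^{\beta/2}$, lemma~\ref{close} and \eqref{smoothw} give
\begin{equation}\label{r3}
\|v-\Gamma_j\|_{*,W}\le C\ep A,\qquad\|v-y_j\|_{*,W}\le CA,\qquad b\le C\ep^nA^{n-1}.
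\end{equation}

{\it Construction.} Let $\Pi$ be a smooth map from $\R^m$ to $B(y_j,2c_0)$ which is the identity on $B(y_j,c_0)$. For a small fixed $c_0$, the integrand
\[
F(x,\Pi(y),p)+(\omega_{\Pi(y)}-\omega_{y_j})(p_1,\dots,p_n)
\]
is convex in $p$ and comparable to $|p|^n$. Let $h=h_j$ minimize its integral in $v+W^{1,n}_0(W)$. Then $\|\nabla h\|_{L^n(W)}\le CA$. By hole filling (see \cite{Gi}) there is $\alpha_1>0$ such that
\begin{equation}\label{r4}
\rho^{\alpha_1}[h]_{C^{\alpha_1}(B_\rho)}\le C\|\nabla h\|_{L^n(B_{2\rho})}
\end{equation}
for all balls $B_{2\rho}\subset W$ of the cylinder with $\rho\le1/10$.

Let $w=v-h$, extended by $0$ outside $W$. Fix $\rho_0\le1/10$. At a point $X\in W$ consider the ball $B_\rho$ of center $X$ and radius $\rho=\min(\rho_0,\frac12\mathrm{dist}(X,\p W))$. If $\rho<\rho_0$, then $w$ vanishes on a fixed portion of $B_{4\rho}$, so $|\langle w\rangle_{B_\rho}|\le C\|\nabla w\|_{L^n(B_{4\rho})}$. With \eqref{r4} and the continuity of $v$, this shows that $w$ is continuous across $\p W$. If $\rho=\rho_0$, then $|\langle w\rangle_{B_\rho}|\le C\rho_0^{-1}\|\nabla w\|_{L^n(W)}$. In both cases \eqref{r3} and \eqref{r4} bound the oscillation of $w$ on $B_\rho$, and we obtain
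\begin{equation}\label{r5}
\sup|w|\le C\rho_0^{-1}\|\nabla w\|_{L^n(W)}+C(\rho_0+\ep)A .
\end{equation}
In particular $\|w\|_{*,W}\le CA$ and $|h-y_j|\le CA<c_0$. A constant $n$-form is a null Lagrangian, so $h$ solves \eqref{EL} in $W$.

{\it Energy estimate.} Test the equation of $h$ with $|w|^2(h-y_j)$. Since $|h-y_j|\le CA$ is small, this gives $\int|\nabla h|^n|w|^2\le CA\int|\nabla h|^{n-1}|w||\nabla w|$, and hence
\begin{equation}\label{hardy}
\int_W|\nabla h|^n|w|^2\le CA^2\int_W|\nabla h|^{n-2}|\nabla w|^2 .
\end{equation}
Put $\Xi=|\nabla v|+|\nabla h|$ and $\mathcal Q=\int_W\Xi^{n-2}|\nabla w|^2$. By \eqref{hardy} and $|w|\le CA$, we have $\int_W\Xi^n|w|^2\le CA^2\mathcal Q$. Now test the equations of $v$ and of $h$ with $w$ and subtract. By \eqref{struct}, \eqref{tau} and Young's inequality,
\[
\mathcal Q\le C\int_W\Xi^n|w|^2+Cb\|w\|_{*,W},\qquad\mbox{so that}\qquad\mathcal Q\le Cb\|w\|_{*,W}.
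\]
By \eqref{r3} this first gives $\|\nabla w\|_{L^n(W)}\le C\ep A$. Then \eqref{r5} with $\rho_0=\ep^{1/2}$ gives
\begin{equation}\label{r6}
\|w\|_{*,W}\le C\ep^{1/2}A,\qquad\mathcal Q\le C\ep^{1/2}Ab .
\end{equation}

{\it Smoothness.} In the variable $e^{-j}(x-z)$, the map $(h-y_j)/A$ solves a system whose coefficients $F(z+e^jx,y_j+Ay,p)$ and $A\,G(z+e^jx,y_j+Ay,p)$ satisfy uniform bounds. This map is locally bounded in $C^{\alpha_1}$ by \eqref{r4}. It is within $C\ep^{1/2}$ of $(\Gamma_j-y_j)/A$ in $W^{1,n}\cap L^\infty$. The latter map is bounded in every $C^k$ by \eqref{smoothw}, and its gradient is bounded away from $0$. By lemma~\ref{A3}, $\|h-y_j\|_{C^k(W(j,5/2))}\le C_kA$ for every $k$. Interpolating with the $L^\infty$ bound, we get $\|h-\Gamma_j\|_{C^5(W(j,2))}\le C\ep^{1/4}A$. This proves \eqref{r1}, because $\ep^{1/4}=\ell^{-\gamma}$.

In particular $|\nabla h|\simeq A$ on $W(j,2)$. Together with \eqref{hardy}, this shows that $\int_{W(j,2)}Q_A(w)\le C\mathcal Q$, and \eqref{r2} follows from \eqref{r6}. \hfill$\Box$

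\subsection{The conservation law for dilations.}

The derivative $\dot v$ is not an admissible test function, so no Pohozaev identity is available for $v$. We use $\dot h_j$ instead. Let $L(x,y,p)=F(x,y,p)+\omega_y(p_1,\dots,p_n)$. For a map $h$ we write $\mathbf h=(h,\nabla h)$ and $L(\mathbf h)=L(x,h,\nabla h)$, and we let $L'=(L_y,L_p)$. For $j$ as in lemma~\ref{repl}, define
\[
H_j=-\int\dot\eta_j\Big\{L_p(\mathbf v)\cdot(\dot h_j\otimes\theta)-L(\mathbf h_j)-\p_t[L_p(\mathbf h_j)]\cdot\big((v-h_j)\otimes\theta\big)\Big\}.
\]
By \eqref{r1}, we make an error $O(\ell^{-\gamma}A^n)$ if we replace $v$ and $h_j$ by $\Gamma_j$ and freeze the coefficients at $Y_j$. The contribution of $\omega$ then cancels, because $\omega$ is linear in the radial derivative. What remains is $\Lambda_\xi\cdot\xi_j-\Lambda$. Thus, by \eqref{dual},
\begin{equation}\label{Hj}
n'H_j=|\xi_j|_{Y_j}^n\,(1+O(\ell^{-\gamma})).
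\end{equation}
Note also that if $j$ and $j+1$ are both $\ell_1$-good, then lemma~\ref{close} and $\dot\Gamma_j=\xi_j$ give
\begin{equation}\label{xi}
|\xi_{j+1}-\xi_j|\le Ca\,\ell_1^{-\beta}=CA_0\,\ell_1^{-\beta/2}.
\end{equation}

\begin{Lma}\label{poho}
Assume that $j$ and $j+1$ both satisfy the assumptions of lemma~\ref{repl} with $\ell=\ell_1$. Then, with $A=|\xi_j|_{Y_j}$,
\[
H_{j+1}-H_j\le A(\Sigma_{j+1}-\Sigma_j)+C\ell_1^{-\gamma}A\,b(j,4)+Ce^jA^n .
\]
\end{Lma}

\noindent{\bf Proof of lemma~\ref{poho}.} Put $\mathcal R=\ell_1^{-\gamma}A\,b(j,4)$ and $\zeta=\eta_{j+1}-\eta_j$. The function $\zeta$ is nonnegative and supported in $W'=\{j\le t\le j+\frac32\}$. Let $h=\chi h_j+(1-\chi)h_{j+1}$ on $W'$, where $\chi=\eta(t-j-\frac12)$. Thus $h=h_j$ where $\dot\eta_j\ne0$, and $h=h_{j+1}$ where $\dot\eta_{j+1}\ne0$. Put $w=v-h$. By lemma~\ref{repl} and \eqref{xi}, we have on $W'$
\begin{equation}\label{p1}
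\begin{gathered}
|\nabla h|\simeq A,\qquad\|h-y_j\|_{C^5}\le CA,\qquad|w|+|\dot h-\xi_j|\le C\ell_1^{-\gamma}A,\\
\int_{W'}Q_A(w)\le C\mathcal R .
\end{gathered}
\end{equation}

Let $T(h)=\nabla^*L_p(\mathbf h)+L_y(\mathbf h)$ be the Euler--Lagrange operator on the cylinder. On $\{j-1<t<j+2\}$ the gradients of $h_j$ and $h_{j+1}$ are close to each other and of size $A$, and $T(h_j)=T(h_{j+1})=0$. So $h_j-h_{j+1}$ solves a linear system which, after division by $A^{n-2}$, is uniformly elliptic with coefficients bounded in $C^3$. Interior estimates and \eqref{r2} give
\[
\|T(h)\|_{C^1(W')}\le CA^{n-2}\|h_j-h_{j+1}\|_{C^3(W')}\le C(A^{n-2}\mathcal R)^{1/2}.
\]
By the Cauchy--Schwarz inequality and \eqref{p1}, it follows that
\begin{equation}\label{p2}
\Big|\int\zeta\,w\cdot\p_tT(h)\Big|\le C\mathcal R .
\end{equation}

Since $\zeta\dot h$ has compact support,
\[
I_B(v;\zeta\dot h)=\int\zeta\,L'(\mathbf v)\cdot\dot{\mathbf h}+\int\dot\zeta\,L_p(\mathbf v)\cdot(\dot h\otimes\theta).
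\]
We expand the first integrand around $\mathbf h$:
\[
L'(\mathbf v)\cdot\dot{\mathbf h}=L'(\mathbf h)\cdot\dot{\mathbf h}+L''(\mathbf h)[\mathbf w,\dot{\mathbf h}]+O(Q_A(w)).
\]
Where $|\nabla w|\le\frac12|\nabla h|$, this is Taylor's formula. Elsewhere each term is $O(|\nabla w|^n)$. By the symmetry of $L''$, the first two terms on the right add up to
\[
\p_t[L(\mathbf h)]+\p_t[L'(\mathbf h)]\cdot\mathbf w ,
\]
except for the terms which come from $\p_tx=e^t\theta$. The integral of these is $O(e^jA^n)$. We integrate by parts, using that $\nabla^*$ commutes with $\p_t$:
\begin{gather*}
\int\zeta\,\p_t[L(\mathbf h)]=-\int\dot\zeta\,L(\mathbf h),\\
\int\zeta\,\p_t[L'(\mathbf h)]\cdot\mathbf w=\int\zeta\,w\cdot\p_tT(h)-\int\dot\zeta\,\p_t[L_p(\mathbf h)]\cdot(w\otimes\theta).
\end{gather*}
The terms containing $\dot\zeta$ add up to $H_j-H_{j+1}$. With \eqref{eqv}, \eqref{p1} and \eqref{p2}, we conclude that
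\[
H_{j+1}-H_j=\sum_i\tau_i(\zeta\dot h)+O(\mathcal R+e^jA^n).
\]

Only the holes which meet $W'$ contribute to the sum. By \eqref{radius} their diameters in the cylinder are at most $C\ell_1^{-2}$. So \eqref{tau} with $e=\zeta(x_i)\xi_j$, together with \eqref{p1} and \eqref{base}, gives
\[
\tau_i(\zeta\dot h)\le\zeta(x_i)f(B_i)\cdot\xi_j+C\ell_1^{-\gamma}Aa_i^{n-1}\le A\,\zeta(x_i)[B_i]+C\ell_1^{-\gamma}Aa_i^{n-1}.
\]
Summing over $i$ proves the lemma. \hfill$\Box$

\subsection{End of the proof of proposition~\ref{neck}.}

Put $\phi_j=\max(|f_j|^*_{Y_j},A_0^{n-1})$. For $\ell_1$-good $j$ define
\[
\Phi_j=\max\big((n'H_j)^{1/n'},A_0^{n-1}\big)\quad\mbox{if }|\xi_j|_{Y_j}\ge A_0/2,\qquad\Phi_j=A_0^{n-1}\quad\mbox{otherwise}.
\]
By \eqref{fj} and \eqref{Hj},
\begin{equation}\label{ends}
|\Phi_j-\phi_j|\le Ca^{n-1}\ell_2^{-\gamma}\qquad\mbox{if $j$ is also $\ell_2$-good}.
\end{equation}
If $j$ and $j+1$ are $\ell_1$-good, we claim that
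\begin{equation}\label{step}
\Phi_{j+1}-\Phi_j\le\Sigma_{j+1}-\Sigma_j+C\ell_1^{-\gamma}b(j,4)+Ce^ja^{n-1}.
\end{equation}
This is clear if $\Phi_{j+1}=A_0^{n-1}$. Otherwise \eqref{Hj} and \eqref{xi} show that lemma~\ref{poho} applies. By concavity,
\[
\Phi_{j+1}-\Phi_j\le(n'H_{j+1})^{1/n'}-(n'H_j)^{1/n'}\le(n'H_j)^{-1/n}(H_{j+1}-H_j).
\]
The claim follows from lemma~\ref{poho}, \eqref{Hj} and $0\le\Sigma_{j+1}-\Sigma_j\le Cb(j,4)$.

The $\ell_1$-good integers form at most $C\ell_1^3$ maximal intervals. Shorten each of them so that it begins at its first $\ell_2$-good element and ends at its last one, and discard it if it has none. We call the resulting intervals {\it runs}. At most $C\ell_2^3$ integers of $[j_-,j_+]$ lie outside the runs. For a run $[j,j']$, \eqref{ends} and \eqref{step} give
\begin{equation}\label{run}
\phi_{j'}-\phi_j\le\Sigma_{j'}-\Sigma_j+Ca^{n-1}\ell_2^{-\gamma}+C\sum_{j\le l<j'}\big(\ell_1^{-\gamma}b(l,4)+e^la^{n-1}\big).
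\end{equation}

Let now $j$ be the last element of a run and $j'$ the first element of the next one. Test \eqref{eqv} with $\zeta e$, where $\zeta=\eta_{j'}-\eta_j$ and $e\in\R^m$. By \eqref{shell}, $\int\zeta|G(x,v,Dv)|\,dx\le Ca^n\ell_2^3$. The holes on which $\zeta$ is not constant have total mass at most $2a^{n-1}\ell_2^{-2}$. Hence \eqref{tau} gives
\[
f_{j'}=f_j+\sum_i\zeta(x_i)f(B_i)+O(a^n\ell_2^3+a^{n-1}\ell_2^{-2}).
\]
The points $Y_j$, $Y_{j'}$ and $Y_{B_i}$ with $\zeta(x_i)\neq0$ are within $Ca\ell_2^3$ of each other, by \eqref{holdv}. By the triangle inequality for $|\cdot|^*_{Y_{j'}}$, \eqref{base} and $a\le\ell_2^{-7}$, we get
\begin{equation}\label{gap}
\phi_{j'}-\phi_j\le\Sigma_{j'}-\Sigma_j+Ca^{n-1}\ell_2^{-2}.
\end{equation}
The same argument applies before the first run, after the last run, and when there is no run at all. In these cases we use the conventions $\eta_{-\infty}=0$, $f_{-\infty}=0$ and $\eta_{+\infty}=1$, $f_{+\infty}=f(B)$, $Y_{+\infty}=Y_B$.

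We add all the inequalities \eqref{run} and \eqref{gap}. Over the runs we have $\sum_lb(l,4)\le Ca^{n-1}$ and $\sum_le^l\le Cr_B\le Ca$. Therefore
\[
[B]\le\phi_{+\infty}\le A_0^{n-1}+\sum_i[B_i]+Ca^{n-1}\big(\ell_1^{-\gamma}+a+\ell_1^3\ell_2^{-\gamma}\big)\le\sum_i[B_i]+Ca^{n-1}\ell_1^{-\gamma}.
\]
This proves proposition~\ref{neck}, with $\kappa=\gamma/(7K)$. \hfill$\Box$

\section{Proof of theorem~\ref{th4}.}

Let $\vartheta=\log t$ with $t=\log(1/|x|)$, so that $|D\vartheta|=e^t/t$. For large $P$ define $\sigma_0$ by $\sigma_0(e^t/t)=\log t$. Then $P^l\sigma_0^{(l)}(P)\to0$ as $P\to\infty$, for every $l\ge1$. By cutting off $\sigma_0'$ far away, we obtain a smooth function $\sigma$ on $[0,\infty)$ which is constant near $0$, equals $\sigma_0$ near infinity, and for which $\sup(|P\sigma'|+|P^2\sigma''|)$ is as small as we wish. Let $y$ be the angle on $S^1$, let $k=2n(n-1)$, and put
\[
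F(y,P)=\frac{P^n}{n}\Big(1-\frac12\sin k(y-\sigma(P))\Big)-(n-1)\int_0^Pr^n\sigma'(r)\,dr,\qquad P=|p| .
\]
The Hessian of $F$ in $p$ differs from $(1-\frac12\sin k(y-\sigma))$ times the Hessian of $|p|^n/n$ by a small multiple of $|p|^{n-2}$. So $F$ satisfies the stated bounds.

On the curve $y=\sigma(P)$ we have $F_P=P^{n-1}$ and $F_y=-(n-1)P^n$. Near the origin $\vartheta=\sigma(|D\vartheta|)$, so the Euler--Lagrange equation for $\vartheta$ is exactly \eqref{loglog}. This equation holds across the origin, because the flux through $\p B(0,r)$ is $O(t^{1-n})$. By approximation it holds against all compactly supported functions in $W^{1,n}\cap L^\infty$. Hence $u=e^{i\vartheta}$ is a critical point on a small ball, and it is discontinuous at $0$. \hfill$\Box$

\appendix
\section{Appendix}

\begin{Lma}\label{A1}{\rm\cite[Theorem 3]{IwS}}
Let $0<\ep\le1/4$, $q=n-\ep$ and $s=q/(1-\ep)$. For every $w\in W^{1,q}_0(B^n,\R^m)$ there are $\psi\in W^{1,s}_0(B^n,\R^m)$ and $Z\in L^s$ such that
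\[
|Dw|^{-\ep}Dw=D\psi+Z,\qquad\|Z\|_{L^s}\le C(n,m)\,\ep\,\|Dw\|_{L^q}^{1-\ep}.
\]
\end{Lma}

\begin{Lma}\label{A2}
There are $q\in(n-1,n)$ and $\lambda<1$ such that, for every ball $B\subset B^n$,
\[
\cA(\tfrac12B)\le\lambda\cA(B)+C\cF(B)^{1/(n-1)} .
\]
\end{Lma}

\noindent{\bf Proof of lemma~\ref{A2}.} Rescale $B$ to the unit ball, so that $V$ becomes $r+|Du|$. Let $S=B\setminus\frac12B$ and $w=\chi(u-\langle u\rangle_S)$, where $\chi\in C_c^\infty(B)$ equals $1$ on $\frac12B$. Then $\|Dw\|_{L^q(S)}\le C\|Du\|_{L^q(S)}$. Write $\mathsf a(p)=F_p(x,u(x),p)$. With $\psi$ and $Z$ given by lemma~\ref{A1}, and with constants independent of $\ep$,
\begin{align*}
c\|Dw\|_{L^q}^q&\le\int\mathsf a(Dw)\cdot Z+\int_S(\mathsf a(Dw)-\mathsf a(Du))\cdot D\psi-\int g\cdot\psi\\
&\le C\ep\|Dw\|_{L^q}^q+C\big(\|Du\|_{L^q(S)}^{n-1}+\cF(B)\big)\|Dw\|_{L^q}^{1-\ep}.
\end{align*}
For small $\ep$ this gives $\int_{B/2}V^q\le C_1\int_SV^q+C\cF(B)^{q/(n-1)}$, with $C_1$ independent of $\ep$. Filling the hole, we obtain
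\[
\cA(\tfrac12B)^q\le2^\ep\frac{C_1}{1+C_1}\cA(B)^q+C\cF(B)^{q/(n-1)} .
\]
It remains to fix $\ep$ so that $2^\ep C_1<1+C_1$. \hfill$\Box$

\medskip
The last lemma is the usual small excess regularity theorem, proved by blow-up as in \cite{Ev}. We include the argument because $F$ degenerates at $p=0$.

\begin{Lma}\label{A3}
Let $F$ satisfy \eqref{hyp}, and let $G$ be smooth for $p\neq0$ and positively $n$-homogeneous in $p$. For every $K\ge1$ and $\alpha_1\in(0,1)$ there is $\ep>0$ with the following property. Let $h\in W^{1,n}(B^n)$ solve $\dv F_p(x,h,Dh)=G(x,h,Dh)$, with $\|h\|_{C^{\alpha_1}}\le K$. Assume that $\|Dh-D\Gamma\|_{L^n}\le\ep$ for some map $\Gamma$ with $\|\Gamma\|_{C^2}\le K$ and $|D\Gamma|\ge1/K$. Then $\|h\|_{C^k(\frac12B^n)}\le C_k$ for every $k$. The constants depend on $F$ and $G$ only through the ellipticity constant and bounds for their derivatives on $\{|y|\le K,\ |p|=1\}$.
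\end{Lma}

\noindent{\bf Proof of lemma~\ref{A3}.} Let $\Psi(t)=t^2+t^n$. For balls $B_r\subset B^n$ with a given center $x_0$, put $p_r=\langle Dh\rangle_{B_r}$ and $X(r)=\langle\Psi(|Dh-p_r|)\rangle_{B_r}$. We claim that there are $\tau,\ep_1>0$ such that
\begin{equation}\label{exc}
\tfrac1{2K}\le|p_r|\le2K\ \mbox{ and }\ X(r)\le\ep_1\quad\Longrightarrow\quad X(\tau r)\le\tfrac12X(r)+r^{\alpha_1/2}.
\end{equation}

Let $l$ be affine, with $|Dl|\simeq1$ and $|h-l|\le Cr^{\alpha_1}$ on $B_r$. By \eqref{struct}, $(F_p(Y,p)-F_p(Y,Dl))\cdot(p-Dl)\ge c\Psi(|p-Dl|)$. We freeze the coefficients at $Y=(x_0,h(x_0))$ and test with $\chi^n(h-l)$, where $\chi$ is a cut-off function for $B_{\tau r}$ in $B_{2\tau r}$. Under the assumptions of \eqref{exc} this gives
\begin{equation}\label{cacc}
X(\tau r)\le C\Big\langle\Psi\Big(\frac{|h-l|}{\tau r}\Big)\Big\rangle_{B_{2\tau r}}+C_\tau r^{\alpha_1}.
\end{equation}

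Suppose that, for a given $\tau$, \eqref{exc} fails along a sequence with $\lambda^2:=X(r)\to0$. Since $X(\tau r)\le C_\tau X(r)$, we have $r^{\alpha_1}=o(\lambda^2)$. The maps
\[
w_\lambda(x)=\frac{h(x_0+rx)-\langle h\rangle_{B_r}-rp_rx}{\lambda r}
\]
are bounded in $W^{1,2}(B^n)$, and the maps $\lambda^{1-2/n}w_\lambda$ are bounded in $W^{1,n}(B^n)$. Along a subsequence, $w_\lambda\to w$ in $L^2$ and, if $n>2$, $\lambda^{1-2/n}w_\lambda\to0$ in $L^n$. Since $|p_r|\simeq1$, we have
\[
|F_p(Y,p_r+p)-F_p(Y,p_r)-F_{pp}(Y,p_r)p|\le C\Psi(|p|).
\]
So $w$ solves an elliptic system with constant coefficients, and $|D^2w|\le C$ on $\frac12B^n$. Apply \eqref{cacc} with the affine map $l$ that corresponds to the first order Taylor polynomial of $w$ at $0$. This yields $\limsup\lambda^{-2}X(\tau r)\le C\tau^2$, which is a contradiction for small $\tau$. The claim is proved.

Choose first $r$ and then $\ep$ small. For every center in $\frac34B^n$, the quantities $X(r)$ and $|p_r-D\Gamma(x_0)|$ are then small. Since $|p_{\tau r}-p_r|\le C_\tau X(r)^{1/2}$, the implication \eqref{exc} can be iterated indefinitely. By Campanato's theorem $Dh$ is H\"older continuous on $\frac34B^n$, with uniform bounds and with $|Dh|\ge1/(2K)$. The system is thus uniformly elliptic with smooth coefficients along $h$, and Schauder theory concludes the proof. \hfill$\Box$

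\end{document}
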